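\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\M}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\zb}{{\bar z}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1.}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Instability of harmonic maps under the Schr\"odinger maps evolution]{Instability of every nonconstant harmonic map from the plane to the sphere under the Schr\"odinger maps evolution}
\author{Claude}
\date{Autonomous unpublished manuscript}

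\begin{document}

\begin{abstract}
We study Schr\"odinger maps from $\R^2$ into $\Sp^2$ near a nonconstant finite energy harmonic map $Q$, of any degree and without symmetry. We prove that $Q$ is unstable in the energy space, and that the instability can take the form of bubbling. Arbitrarily small smooth perturbations of $Q$ lead to solutions that concentrate a bubble at an arbitrarily small scale. In degree at least two, $Q$ is unstable even modulo the symmetries of the equation. This confirms a possibility raised by Lawrie, L\"uhrmann, Oh and Shahshahani, and shows that the known stability theorems in degree at least three fail once equivariance is dropped. The proof shows that radiation of small energy can steer the solution along every horizontal path of a natural connection on the space of rational maps, and that such paths lead from every point to the boundary of that space.
\end{abstract}

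\maketitle

\section{Introduction}

A Schr\"odinger map from the plane into the sphere is a solution $u\colon I\times\R^2\to\Sp^2\subset\R^3$ of
\begin{equation}\label{SM}
\partial_t u=\tfrac14\,u\times\Delta u .
\end{equation}
The factor $\frac14$ is a choice of time unit. The energy $E(u)=\frac12\int|\nabla u|^2$ is conserved and scale invariant. The stationary solutions of finite energy are the harmonic maps. In a stereographic coordinate they are the rational functions of $z=x_1+ix_2$ or of $\zb$. Those of degree $k$ have energy $4\pi|k|$, the least possible in their homotopy class.

Lawrie, L\"uhrmann, Oh and Shahshahani \cite{LLOS} proved that many harmonic maps are asymptotically stable when the domain is the hyperbolic plane. They suggested in \cite[\S1.3]{LLOS} that on the Euclidean plane no harmonic map may withstand general perturbations of small energy. In this article we prove this for every nonconstant harmonic map. We also show that such perturbations can drive the solution arbitrarily close to a singularity.

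\subsection{Main result}

\begin{theorem}\label{thm:main}
Let $Q\colon\R^2\to\Sp^2$ be a nonconstant harmonic map of finite energy. Let $\tau>0$, $M>0$ and $j\in\mathbb N$. There exist a smooth solution $u$ of \eqref{SM} on an interval $[0,T]$, with $u(0)$ constant outside a compact set, and a harmonic map $Q'$ of the same degree as $Q$, such that
\begin{gather}
\|u(0)-Q\|_{L^\infty}+\|\nabla(u(0)-Q)\|_{H^j}<\tau,\qquad \|\nabla(u(T)-Q')\|_{L^2\cap L^\infty}<\tau,\label{close}\\
\|\nabla Q'\|_{L^\infty}>M,\qquad \|\nabla(Q'-Q)\|_{L^2}>\sqrt{8\pi}-\tau .\label{far}
\end{gather}
If $|\deg Q|\ge2$, the last inequality also holds with $Q$ replaced by any of the maps $R\,Q(az+z_0)$, where $R\in SO(3)$, $a\in\C\setminus\{0\}$ and $z_0\in\C$.
\end{theorem}

The restriction in the last sentence is necessary, since all harmonic maps of degree one are related by these symmetries. Theorem~\ref{thm:main} rests on a more general statement, which needs some notation.

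\subsubsection*{Horizontal paths of harmonic maps}
After a reflection of the domain and a rotation of the target, $Q$ belongs to the complex manifold $\M_k$ of rational functions of degree $k\ge1$ that vanish at infinity. If $\mathfrak q$ is the monic denominator of $Q$, the tangent space at $Q$ consists of the functions $P/\mathfrak q^2$ with $P$ a polynomial of degree less than $2k$. For $Q$, and for a tangent vector, we write $c_n$ for the coefficient of $z^{-n}$ at infinity. Put
\[
\omega(f)=(1+|f|^2)^{-2},\qquad \jp{h,\eta}_Q=\int_\C h\,\bar\eta\,\omega(Q)\,dx .
\]
This pairing converges if $c_1(h)=0$ or $c_1(\eta)=0$. Call $\eta$ \emph{vertical} if $c_1(\eta)=c_2(\eta)=0$, and call $h$ \emph{horizontal} if it is orthogonal to all vertical vectors. For $(\alpha,\beta)\in\C^2$ there is a unique tangent vector $h=X_Q(\alpha,\beta)$ with
\begin{equation}\label{X}
c_1(h)=\alpha,\qquad \jp{h,\eta}_Q=i\pi\beta\,\overline{c_2(\eta)}\quad\text{whenever }c_1(\eta)=0 .
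\end{equation}
It depends smoothly on $Q$, and $X_Q$ is a linear isomorphism from $\C^2$ onto the horizontal space. A \emph{horizontal path} is a piecewise smooth path in $\M_k$ with horizontal velocity. This notion is invariant under translations and dilations of $z$.

\begin{theorem}\label{thm:shadow}
If $Q,Q'\in\M_k$ are joined by a horizontal path, then for all $\tau>0$ and $j\in\mathbb N$ there is a smooth solution on some interval $[0,T]$, with $u(0)$ constant outside a compact set, that satisfies \eqref{close}.
\end{theorem}

\begin{remark}
In Theorem~\ref{thm:main} the data and the time $T$ depend on $M$. We do not prove that a single smooth solution starting near $Q$ blows up in finite or infinite time.
\end{remark}

\subsection{Main ideas for the proof of Theorem~\ref{thm:main}}

\subsubsection*{Radiation as a control}
We place $Q$ inside a background solution $v$ of small energy and length scale $1/\eps$. Near the origin, $\partial_\zb v$ is close to an affine function of $\zb$. Its two coefficients act as forces on $c_1$ and $c_2$. On the time scale $\eps^{-2}$ the solution then follows the equation $\partial_sQ=X_Q(\alpha,\beta)$. The first control costs almost no energy. The second is scale critical, but its cost can be made small by spreading it over many scales.

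\subsubsection*{Reaching the boundary of $\M_k$}
Two complex controls have to degenerate an arbitrary point of a $2k$-dimensional manifold whose metric is not explicit. Increasing $c_1$ splits off one large bubble and leaves a cluster of degree $k-1$ at its center. We find explicit curves along which the large bubble moves away and shrinks while the leading force on the cluster vanishes. These curves come in from infinite scale. We can step onto one of them at small cost because the residue of the cluster has logarithmically large inertia. The extracted bubble is then collapsed.

\subsubsection*{The adiabatic limit}
The linearized operator has zero modes, resonances and no spectral gap. We avoid both modulation equations and dispersive estimates for it. Two energy identities for time derivatives of $u$ show that $\partial_tu$ is almost holomorphic on a large region. Cauchy's formula and compactness then identify the motion.

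\subsection{Motivation and related works}
Earlier results on \eqref{SM} near a nonconstant harmonic map concern, as far as we know, only $k$-equivariant solutions. In that class the map $z^k$ is asymptotically stable in the energy space for $k\ge4$ by Gustafson--Kang--Tsai \cite{GKT}, and for $k=3$ by Gustafson--Nakanishi--Tsai \cite{GNT}. For $k=2$, Bejenaru--Pillai--Tataru \cite{BPT} proved global existence and stability in $\dot B^1_{2,1}$. For $k=1$, Bejenaru--Tataru \cite{BT} proved instability in the energy space. Finite time blow-up for $k=1$ was constructed by Merle--Rapha\"el--Rodnianski \cite{MRR}, Perelman \cite{Per} and Jendrej--Xu--Yuan--Zhao \cite{JXYZ}. Thus Theorem~\ref{thm:main} is essentially known in degree one, and is new in every higher degree. Yin \cite{Yin} constructed equivariant bubble towers at higher energies.

Without symmetry, asymptotic stability is known on the hyperbolic plane \cite{LLOS,Li}. For the heat flow on $\R^2$ it is known in degree one under decaying perturbations \cite{DV}.

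Several ideas below are borrowed. That slowly decaying data can prescribe the motion of a bubble was shown in \cite{GNT} for the $2$-equivariant heat flow. Approximating slow dynamics by a motion on the moduli space goes back to Manton \cite{Man}; see Speight \cite{Sp} for a theorem on wave maps, and Ward \cite{Ward} for the infinite inertia of the residue. The positivity in \eqref{Boch} is the Bogomol'nyi structure exploited in \cite{RS,MRR}. The frame in Section~\ref{s:back} is that of Chang--Shatah--Uhlenbeck \cite{CSU}.

\section{Geometric and analytic preliminaries}

\subsection{Notation and conventions}
We identify $x$ with $z$, and write $\jp x=(1+|x|^2)^{1/2}$. Norms of functions and sections without a subscript are $L^2$ norms. The stereographic coordinate of $u$ is $w=(u_1+iu_2)/(1+u_3)$, which vanishes at $N=(0,0,1)$. A harmonic map and its coordinate are denoted by the same letter. Equation \eqref{SM} reads
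\begin{equation}\label{weq}
w_{z\zb}=-iw_t+G(w),\qquad G(w)=\frac{2\bar w\,w_zw_\zb}{1+|w|^2}.
\end{equation}

\subsection{The covariant formulation}
We regard $u^*T\Sp^2$ as a Hermitian line bundle, with $i=u\times$ and covariant derivative $D$. The Hermitian product of two sections is written $Y_1\bar Y_2$. The curvature is $[D_a,D_b]=i\Im(\partial_au\,\overline{\partial_bu})$. Set
\[
p=\tfrac12(\partial_1u-i\partial_2u),\qquad q=\tfrac12(\partial_1u+i\partial_2u),\qquad V=\partial_tu,\qquad \kappa=\tfrac12(V\bar q-p\bar V).
\]
For a solution of \eqref{SM},
\begin{equation}\label{cov}
V=iD_zq,\quad D_tq=D_\zb V,\quad D_tp=D_zV,\quad [D_t,D_z]=\kappa,\quad [D_t,D_\zb]=-\bar\kappa .
\end{equation}
Since $[D_z,D_\zb]=\frac12(|p|^2-|q|^2)$, every section $Y\in H^1$ satisfies
\begin{equation}\label{Boch}
\|D_zY\|^2=\|D_\zb Y\|^2+\tfrac12\int(|p|^2-|q|^2)|Y|^2 .
\end{equation}
The linearized equation, which $V$ satisfies, is
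\begin{equation}\label{lin}
\mathcal L_uY:=D_tY-iD_zD_\zb Y-\tfrac i2\big(|q|^2Y-pq\bar Y\big)=0 .
\end{equation}

\subsection{Standard facts}
For $u(0)-N\in H^\infty$ there is a unique maximal solution with $u-N\in C_tH^\infty$, and it continues as long as $\|\nabla u\|_{L^\infty}$ stays bounded \cite{SSB,DW,McG}. The energy estimates behind this result also show that Schwartz data give Schwartz solutions, and that solutions depend smoothly on a parameter in the data. Such data of small energy give global solutions \cite{BIKT}.

We use Dufresnoy's inequality \cite[Ch.~6]{Hay}. If $f$ is meromorphic on the disc $D(z_0,r)$ and $\mathcal A=\int_{D(z_0,r)}|f'|^2\omega(f)\le\pi/2$, then
\begin{equation}\label{Duf}
|f'(z_0)|\lesssim r^{-1}\mathcal A^{1/2}(1+|f(z_0)|^2).
\end{equation}
A sequence of rational maps of degree $k$ has a subsequence that converges, away from finitely many points, to a rational map of degree $k'\le k$. If $k'=k$, the convergence is smooth on the Riemann sphere. In particular, a subset of $\M_k$ is relatively compact if $\|\nabla Q\|_{L^\infty}$ is bounded on it and $|Q|\le1$ outside a fixed disc.

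\section{Reduction of the main theorems to three propositions}

We say that a sequence of maps \emph{collapses to a point} if its energy outside some discs of radii tending to zero tends to zero.

\begin{proposition}[Horizontal paths reach the boundary]\label{p:hor}
Every $Q\in\M_k$ is joined by horizontal paths to maps $Q_n$ with $\|\nabla Q_n\|_{L^\infty}\to\infty$. If $k\ge2$, they can be chosen so that no subsequence collapses to a point.
\end{proposition}

The background is built in variables $(s,y)\in\R\times\C$. Given $A,B\in C_c^\infty((0,1);\C)$ and a small $\delta>0$, put $S=e^{1/\delta}$. Let $\mathring w$ solve \eqref{weq}, and let $\varphi$ solve the linearization of \eqref{weq} at $\mathring w$, with
\[
\mathring w(0,y)=i\delta B(\delta\log|y|^2)\,\frac{\bar y}{y},\qquad \varphi(0,y)=2\delta A(\delta\log|y|^2)\,\frac1y .
\]
Both data vanish for $|y|\le1$.

\begin{proposition}[Backgrounds]\label{p:back}
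On $[0,S]$ we have $\|\mathring w\|_{L^\infty}+\|\nabla\mathring w\|\lesssim\sqrt\delta$. There are smooth functions $\alpha,\beta$ such that $\mathring w=\frac12\beta(s)\bar y^2+O(|y|^4)$, $\varphi=-2i\alpha(s)\bar y+O(|y|^3)$, and
\begin{equation}\label{controls}
\int_0^S\Big|\alpha(s)-\frac\delta sA(\delta\log s)\Big|+\Big|\beta(s)-\frac\delta sB(\delta\log s)\Big|\,ds\lesssim_{A,B}\sqrt\delta .
\end{equation}
\end{proposition}

Fix $\delta$, let $\eps>0$ be small, and put $\Lambda=\log(1/\eps)$. Let $v$ be the solution of \eqref{SM} whose coordinate $w_v$ has data $(\mathring w+\eps\Lambda\varphi)(0,\eps x)$. Let $\chi\in C_c^\infty(D(0,1))$ equal $1$ on $D(0,\frac12)$.

\begin{proposition}[Adiabatic limit]\label{p:adia}
Suppose that $Q(s)\in\M_k$ solves $\partial_sQ=X_Q(\alpha(s),\beta(s))$ on $[0,S]$. For small $\eps$, the solution $u$ with data
\[
w(0,x)=\chi(\eps x)\,Q(0,x)+w_v(0,x)
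\]
exists on $[0,S\eps^{-2}]$ and satisfies $|\nabla u|\lesssim\jp x^{-2}+\eps$. Moreover $u(\eps^{-2}s)\to Q(s)$ in $C^1_{loc}$ as $\eps\to0$, uniformly in $s$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:shadow}]
After reparametrization, the path solves $\dot Q=X_Q(A,B)$ on $[0,1]$ with $A,B\in C_c^\infty(0,1)$. By \eqref{controls} and Gronwall's inequality, the solution of $\partial_sQ=X_Q(\alpha,\beta)$ with $Q(0)=Q$ exists on $[0,S]$ for small $\delta$, and $Q(S)\to Q'$ as $\delta\to0$.

Apply Proposition~\ref{p:adia} and set $T=S\eps^{-2}$. As $\eps\to0$, the first expression in \eqref{close} is $O(\sqrt\delta)+o(1)$, and $E(u)=4\pi k+O(\delta)+o(1)$. Local convergence and the gradient bound give $\|\nabla(u(T)-Q(S))\|_{L^\infty}\to0$. Local convergence and conservation of energy give $\|\nabla(u(T)-Q(S))\|\lesssim\sqrt\delta+o(1)$. Choose first $\delta$ and then $\eps$ small.
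\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We take $Q'=Q_n$ from Proposition~\ref{p:hor} with $n$ large, and apply Theorem~\ref{thm:shadow}. Only the lower bounds on the distance remain to be checked.

Suppose that along a subsequence the maps $\tilde Q_n=R_nQ_n(a_nz+z_n)$ satisfy $\|\nabla(\tilde Q_n-Q)\|\le\sqrt{8\pi}-\tau$. Pass to a weak limit $Q_\infty$, of degree $k'$. Then
\[
\|\nabla(\tilde Q_n-Q)\|^2\to\|\nabla(Q_\infty-Q)\|^2+8\pi(k-k').
\]
So $k'=k$ and the convergence is smooth. Since $\|\nabla Q_n\|_{L^\infty}\to\infty$, we get $a_n\to0$, and $Q_n$ collapses to a point. This is impossible if $a_n=1$ or if $k\ge2$.
\end{proof}

\section{Horizontal paths of harmonic maps}

In this section we prove Proposition~\ref{p:hor}. For $k=1$ every path is horizontal and there is nothing to prove, so let $k\ge2$. When $c_1(Q)\ne0$ we write
\[
F=1/Q=\lambda z+b+W,\qquad \lambda=1/c_1,\quad b=-c_2/c_1^2,\quad W\in\M_{k-1}.
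\]
The pairing has the same form in the coordinate $F$, and the vertical vectors are the variations of $W$. A path $(\lambda,b)$ has a horizontal lift, which continues as long as it stays in a compact subset of $\M_k$.

\subsection{The size of the inner cluster}
For $F_0=\lambda z+W$ define
\[
Y=F_0-zF_0'=W-zW',\qquad I(F_0)=\frac{\pi}{|\lambda|^2}+\int\big(|zF_0'|^2-|F_0|^2-1\big)\,\omega(F_0)\,dx .
\]
The vector $Y$ is vertical, being the derivative of $F_\mu=\lambda z+\mu W(z/\mu)$ at $\mu=1$. In Lemmas~\ref{l:size} and~\ref{l:growth}, the norm of a vertical vector is the one given by $\jp{\cdot,\cdot}_{F_0}$.

\begin{lemma}\label{l:size}
We have $dI(\eta)=2\Re\jp{\eta,Y}_{F_0}$ for $\eta=\dot\lambda z+\dot W$, and $\|Y\|^2\le2I$. Put $\ell=I^{1/2}$. There is an absolute constant $C_0$ such that:
\begin{enumerate}
\item[(i)] $|F_0|\ge1$ for $|z|\ge C_0(\ell+|\lambda|^{-1})$;
\item[(ii)] if $C_0|\lambda|\ell\le1$, then $|W|\le1$ for $|z|\ge C_0\ell$.
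\end{enumerate}
\end{lemma}

\begin{proof}
The variation of $|F_0'|^2\omega(F_0)=\partial_z\partial_\zb\log(1+|F_0|^2)$ is $2\Re\partial_z(\eta\overline{F_0'}\omega(F_0))$. The variation of $-(1+|F_0|^2)^{-1}$ is $2\Re(\eta\bar F_0)\omega(F_0)$. Integrate by parts against $|z|^2$. The boundary term at infinity is $2\pi\Re(\dot\lambda\bar\lambda)|\lambda|^{-4}$, which cancels the variation of $\pi|\lambda|^{-2}$. This proves the formula for $dI$.

The integrand of $I(F_\mu)$ differs from that of $I(\lambda z)=0$ by $O(\mu^2\jp z^{-4})$ on $|z|\ge C\mu$. The disc $|z|\le C\mu$ contributes $O(\mu^2)$. Hence $I(F_\mu)\to0$ as $\mu\to0$, and
\[
I(F_0)=2\int_0^1\mu^3\int|Y|^2\omega(\mu F_0)\,dx\,d\mu\ge\tfrac12\|Y\|^2 .
\]

Apply \eqref{Duf} to $|z_0|F_0(z)/z$ on $D(z_0,|z_0|/2)$. This gives
\begin{equation}\label{Ypt}
|Y(z)|\lesssim\ell|z|^{-1}(1+|F_0(z)|^2)\qquad\text{for }|z|\ge C\ell .
\end{equation}
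Let $r_*$ be the least radius outside which $|F_0|\ge1$, and let $r\ge\max(r_*,C\ell)$. The function $(z/F_0)'=Y/F_0^2$ is holomorphic on $|z|\ge r$, is $O(z^{-2})$, and is $O(\ell/r)$ on $|z|=r$. By the maximum principle,
\begin{equation}\label{zF}
|z/F_0-1/\lambda|\lesssim\ell r/|z|\qquad\text{for }|z|\ge r .
\end{equation}
If $r_*\ge C\ell$, evaluate this with $r=r_*$ at a point of that circle where $|F_0|=1$. We get $r_*\le|\lambda|^{-1}+C\ell$, which is (i).

Under the hypothesis of (ii), \eqref{zF} gives $|W|\le1$ for $|z|\ge C/|\lambda|$. So the least radius $r_*'$ outside which $|W|\le1$ is $O(1/|\lambda|)$. If $r_*'\ge C\ell$, then \eqref{Ypt} and the maximum principle give $|Y|\lesssim\ell/|z|$ for $|z|\ge r_*'$. Since $(W/z)'=-Y/z^2$, the same bound holds for $W$. Hence $r_*'\lesssim\ell$.
\end{proof}

\subsection{The force on the cluster}
Put $g(b)=b^2-\log(1+b^2)$. For $F=\lambda z+b+W$ we always write $F_0=F-b$ and $\ell=I(F_0)^{1/2}$.

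\begin{lemma}\label{l:growth}
Consider a horizontal path with $\lambda>0$, $0\le b\le b_1$ and $10C_0\lambda\ell\le1$. Put
\[
L=\log\frac1{C_0\lambda\ell},\qquad \nu=|\dot b|+b\frac{|\dot\lambda|}\lambda,\qquad \mathfrak f=\frac1\lambda\Big(\frac{b\dot b}{1+b^2}-\frac{g(b)}{b^2}\frac{\dot\lambda}\lambda\Big).
\]
Then $|\dot\ell|\lesssim_{b_1}L^{-1/2}|\mathfrak f|+\nu\ell$.
\end{lemma}

\begin{proof}
Let $\rho=C_0\ell$. The weights $\omega(F)$ and $\omega(F_0)$ are comparable, and on $|z|\ge\rho$ they are comparable to the radial weight $\omega(\lambda z)$. A vertical vector has an expansion $\eta=\sum_{n\ge1}\eta_nz^{-n}$ there. By orthogonality of the Laurent terms,
\begin{equation}\label{Laur}
|\eta_1|\lesssim L^{-1/2}\|\eta\|,\qquad \Big|\eta-\frac{\eta_1}z\Big|\lesssim\frac{\ell\|\eta\|}{|z|^2}\ \text{ for }|z|\ge2\rho,\qquad \int_{|z|>\rho}|W|^2\omega(\lambda z)\lesssim\|Y\|^2\lesssim\ell^2 .
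\end{equation}
We claim that for vertical $\eta$,
\begin{align}
\big|\jp{\dot\lambda z+\dot b,\eta}_F-\jp{\dot\lambda z,\eta}_{F_0}\big|&\lesssim(L^{-1/2}|\mathfrak f|+\nu\ell)\|\eta\|,\label{force1}\\
\big|\jp{\dot\lambda z,\eta}_{F_0}\big|&\lesssim|\dot\lambda|\lambda^{-1}\ell\|\eta\| .\label{force2}
\end{align}

The difference in \eqref{force1} is $\int\bar\eta\,\Phi(z,F_0(z))\,dx$, where
\[
\Phi(z,f)=\dot b\,\omega(b+f)+\dot\lambda z\big(\omega(b+f)-\omega(f)\big).
\]
We have $|\Phi|\lesssim\nu\jp{\lambda z}\omega(f)$ and $|\nabla_f\Phi|\lesssim\nu\jp{\lambda z}\jp f^{-5}$. The disc $|z|\le2\rho$ contributes $O(\nu\ell\|\eta\|)$ by Cauchy--Schwarz. Outside it, replacing $F_0$ by $\lambda z$ costs $O(\nu\ell\|\eta\|)$ by \eqref{Laur}.

The function $\phi(z)=\Phi(z,\lambda z)$ satisfies $|\phi|\lesssim\nu\omega(\lambda z)$ and $|\phi-\phi(0)|\lesssim\nu|\lambda z|$. The radial function $\phi(0)1_{|\lambda z|\le1}$ is orthogonal to $\eta$ on circles. After subtracting it, we see that $\eta-\eta_1/z$ contributes $O(\nu\ell\|\eta\|)$. The remaining term is $\bar\eta_1\big(\int_\C\phi/\zb+O(\nu\ell)\big)$.

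To compute this integral, note that $z\,\omega(\lambda z)/\zb$ has zero angular mean. Moreover, with $f=b+\lambda z$, we have $(\dot b+\dot\lambda z)\omega(f)=\partial_zH$ for the smooth decaying function
\[
H=\frac1\lambda\Big[\Big(\dot b-b\frac{\dot\lambda}\lambda\Big)\frac f{1+|f|^2}+\frac{\dot\lambda}\lambda\,\frac1{\bar f^2}\Big(\log(1+|f|^2)-\frac{|f|^2}{1+|f|^2}\Big)\Big].
\]
Hence $\int\phi/\zb=-\pi H(0)=-\pi\mathfrak f$, and \eqref{force1} follows. The same splitting proves \eqref{force2}, because $z\,\omega(\lambda z)$ is orthogonal to $\eta$ on each circle $|z|=r\ge\rho$.

Horizontality means that $\jp{\dot F,\eta}_F=0$ for vertical $\eta$. Taking $\eta=\dot W$ gives
\[
\|\dot W\|\lesssim L^{-1/2}|\mathfrak f|+(\nu+|\dot\lambda|/\lambda)\ell .
\]
Taking $\eta=Y$ gives $\dot I=2\Re\big(\jp{\dot F_0,Y}_{F_0}-\jp{\dot F,Y}_F\big)$. The terms containing $\dot W$ are $O(b\|\dot W\|\ell)$, and the others are bounded by \eqref{force1}. The lemma follows.
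\end{proof}

\subsection{Proof of Proposition~\ref{p:hor}}
If $c_1(Q)=0$, move for a short time along $X_Q(1,0)$. Then translate $z$ so that $b=0$, and let $\ell_0$ be the value of $\ell$. We choose a large $b_1$, then a large $m$, then a small $b_*>0$.

\step{Step 1: Extracting a bubble}
We lift the following three paths in turn.
\begin{enumerate}
\item[(a)] With $b=0$, move $\lambda$ within $\C\setminus\{0\}$ to $\lambda_*=\sqrt{g(b_*)}/m$.
\item[(b)] With $\lambda=\lambda_*$, increase $b$ from $0$ to $b_*$.
\item[(c)] With $\lambda=\sqrt{g(b)}/m$, increase $b$ from $b_*$ to $b_1$.
\end{enumerate}
Along (a), $\ell=\ell_0$ by Lemma~\ref{l:size}, since $Y$ is vertical. Along (b), $\int|\mathfrak f|\le b_*^2/\lambda_*\lesssim m$. As long as $\ell$ is bounded there, $L\to\infty$ when $b_*\to0$. Along (c), the identity $g'=2b^3/(1+b^2)$ gives $\mathfrak f=0$ and $\nu\lesssim|\dot b|$.

Lemma~\ref{l:growth} and a continuity argument now give
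\[
\ell\le C(b_1)(\ell_0+1)\qquad\text{along (b) and (c).}
\]
The hypothesis $10C_0\lambda\ell\le1$ persists because $\lambda\le b_1/m$.

By Lemma~\ref{l:size}, $|Q|\le1$ outside a fixed disc along the whole lift. If the lift ceases to exist, $\|\nabla Q\|_{L^\infty}$ is therefore unbounded. In that case we are done: the residue $c_1=1/\lambda$ stays away from zero, so no subsequence collapses to a point.

Otherwise we reach $b=b_1$. Dilate $z$ by the factor $b_1/\lambda$, and put $\sigma=1/b_1$. By Lemma~\ref{l:size}(ii) and the maximum principle,
\begin{equation}\label{extracted}
Q\to\frac\sigma{z+1}\quad\text{locally uniformly on the Riemann sphere minus }\{0\},\text{ as }m\to\infty .
\end{equation}

\step{Step 2: Configurations with two clusters}
Let $\vartheta$ be a smooth function that is positive except at $0$ and $-1$, equals the squared distance to these points near them, and is constant outside $D(0,2)$. Put $\Theta(Q)=\int\vartheta|Q'|^2\omega(Q)$. By \eqref{extracted}, $\Theta\lesssim\sigma^2\log(1/\sigma)$ for large $m$. As in Lemma~\ref{l:size}, and since $|\nabla\vartheta|^2\lesssim\vartheta$,
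\begin{equation}\label{Theta}
|d\Theta(\eta)|\lesssim\Theta^{1/2}\Big(\int_{D(0,2)}|\eta|^2\omega(Q)\Big)^{1/2}.
\end{equation}

Fix a small absolute constant $r>0$. By \eqref{Duf} there is $\Theta_0>0$ such that $\Theta\le\Theta_0$ implies $|Q|\le r$ outside $D(0,2r)\cup D(-1,2r)$. Along a path on which $\Theta\le\Theta_0$, the number of poles in each disc is constant. So
\[
Q=\frac\gamma{z-a}+O(r)\ \text{ on }D(-1,\tfrac12),\qquad |a+1|<2r,\quad 0<|\gamma|\lesssim r^2,
\]
and the other $k-1$ poles lie in $D(0,2r)$. On these configurations define
\[
\jp{h,\eta}_*=\int\Big(h\bar\eta\,\omega(Q)-1_{|z|>2}\frac{c_1(h)\overline{c_1(\eta)}}{|z|^2}\Big)dx .
\]
Expanding in Laurent series on $|z|>2$, where $|Q|\lesssim r/|z|$, shows that $\|\eta\|_*^2$ is comparable to $\int_{D(0,2)}|\eta|^2\omega(Q)$. Let $h$ be the tangent vector with $\jp{\eta,h}_*=c_2(\eta)$ for all $\eta$. It is horizontal and depends smoothly on $Q$.

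Put $\Gamma=\log(1/|\gamma|)$. Near $a$, the weight $\omega(Q)$ is comparable to $\min(1,|z-a|^4/|\gamma|^4)$. Write a tangent vector as
\[
\eta=\frac{\eta'}{z-a}+\frac{\eta''}{(z-a)^2}+\eta_{reg},\qquad \eta'=d\gamma(\eta).
\]
Orthogonality of Laurent terms gives
\begin{equation}\label{etaA}
\Gamma^{1/2}|\eta'|+|\gamma|^{-1}|\eta''|+\sup_{D(a,1/4)}|\eta_{reg}|\lesssim\|\eta\|_* .
\end{equation}
Now $c_2(\eta)$ is the sum of the residues of $z\eta$. The pole $a$ contributes $a\eta'+\eta''$. The other poles contribute $O(r\|\eta\|_*)$, as we see by averaging over circles $3r<|z|<4r$. Therefore $\|h\|_*\lesssim\Gamma^{-1/2}+r$, which is small.

Test with the tangent vector $e=(z-a)^{-1}$, for which $c_2(e)=a$. By \eqref{etaA},
\[
\bar a=\jp{h,e}_*=d\gamma(h)\int_{D(a,1/4)}\frac{\omega(Q)}{|z-a|^2}\,dx+O(\|h\|_*).
\]
The integral is comparable to $\Gamma$. Hence $|d\gamma(h)|\gtrsim1/\Gamma$.

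\step{Step 3: Collapse}
Follow the horizontal vector field $-\frac\gamma{|\gamma|}\frac h{d\gamma(h)}$, along which $|\gamma|$ decreases at unit speed. Initially $|\gamma|\le2\sigma$, and the field has norm $O(\Gamma)$. By \eqref{Theta},
\[
\Theta^{1/2}\lesssim\sigma\log\frac1\sigma+\int_0^{2\sigma}\log\frac1t\,dt\lesssim\sigma\log\frac1\sigma .
\]
So $\Theta<\Theta_0$ persists if $b_1$ is large. The trajectory either leaves every compact subset of $\M_k$ or reaches $\gamma\to0$. In both cases $\|\nabla Q\|_{L^\infty}$ is unbounded. Each of the two discs contains a pole, and $|Q|\le r$ on their boundaries, so no subsequence collapses to a point. \qed

\section{Construction of the background}\label{s:back}

In this section we prove Proposition~\ref{p:back}. We write $w=\mathring w$ and $y=re^{i\theta}$, and $\mathring v$ for the corresponding map. Constants depend on $A$ and $B$ but not on $\delta$.

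The data have energy $O(\delta)$, so $\mathring v$ is global. By uniqueness, $w$ has the single angular mode $e^{-2i\theta}$. Hence $|w|/r\lesssim|\nabla w|$ and $\|w\|_{L^\infty}\lesssim\|\nabla w\|\lesssim\sqrt\delta$. By \eqref{lin}, $\varphi$ has only the modes $e^{-i\theta}$ and $e^{-3i\theta}$. This gives the stated expansions at the origin.

\step{Step 1: The free evolution}
Let $F\in C_c^\infty(0,1)$, and let $\Phi^0$ solve $\partial_s\Phi^0=\frac i4\Delta\Phi^0$ with data $\delta F(\delta\log r^2)/y$. The data have $L^2$ norm $O(\sqrt\delta)$. The kernel $(i\pi s)^{-1}e^{i|y|^2/s}$ gives
\begin{equation}\label{free}
\partial_{\bar y}\Phi^0(s,0)=-\frac\delta s\int_0^\infty F(\delta\log(s\rho))e^{i\rho}\,d\rho=-\frac{i\delta}s\big(F(\delta\log s)+O(\delta)\big).
\end{equation}
For the last step, freeze $F$ at $\rho=1$ on the interval $(0,1)$, and integrate by parts twice on $(1,\infty)$.

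\step{Step 2: The equations in a radially parallel frame}
Let $f$ be either $\partial_{\bar y}w$ or $\varphi$, and put
\[
\Phi=\frac{e^{-i\varsigma}f}{1+|w|^2},\qquad \varsigma=-2\int_r^\infty\frac{\Im(\bar w\,\partial_rw)}{1+|w|^2}\,dr=O(\delta).
\]
In this frame the connection form $\mathcal A$ has $\mathcal A_r=0$ and $\mathcal A_\theta=4|w|^2/(1+|w|^2)$. Integrating $\partial_r\mathcal A_s=\Im(\partial_r\mathring v\,\overline{\partial_s\mathring v})$ and using \eqref{SM} gives
\[
\mathcal A_s=-\frac18\mathfrak h+\frac14\int_r^\infty\mathfrak h\,\frac{dr}r,\qquad \mathfrak h=|\partial_r\mathring v|^2-r^{-2}|\partial_\theta\mathring v|^2 .
\]
By \eqref{cov} and \eqref{lin}, in both cases $(\partial_s-\frac i4\Delta)\Phi=\mathcal N$, where $\mathcal N$ is a sum of terms $\mathcal V\Phi$, $\mathcal V\bar\Phi$ and $\mathcal V\partial_\theta\Phi$. Each potential $\mathcal V$ is a multiple of $\mathcal A_s$, $\mathcal A_\theta/r^2$ or $\mathcal A_\theta^2/r^2$, or is quadratic in $\nabla\mathring v$. Hardy's inequality gives $\|\mathcal V\|_{L^p}\lesssim\|\nabla w\|_{L^{2p}}^2$ for $p=2,6$. The operator $\partial_\theta$ is bounded on the finitely many modes that occur.

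\step{Step 3: Strichartz estimates}
Let $\cS=r\partial_r+2s\partial_s$. Let $\|\Phi\|_{\mathcal X}$ be the sum of the norms of $\Phi$ and $\cS\Phi$ in $L^\infty_sL^2_y$, $L^4_sL^4_y$ and $L^{12/5}_sL^{12}_y$ on $[0,S]$. Equivariance gives
\[
|\cS w|\lesssim\|\nabla\cS w\|,\qquad |\cS w|/r\lesssim|\nabla\cS w|,\qquad |\cS\varsigma|\lesssim\|\nabla w\|\big(\|\nabla w\|+\|\nabla\cS w\|\big).
\]
Let $\Phi_1$ be the function $\Phi$ that corresponds to $f=\partial_{\bar y}w$. As long as $\|\nabla w\|_{\mathcal X}$ is small, these bounds and the Calder\'on--Zygmund inequality give
\[
\|\nabla w\|_{\mathcal X}\lesssim\|\Phi_1\|_{\mathcal X},\qquad \|\mathcal V\|_{L^2_{s,y}}+\|\cS\mathcal V\|_{L^2_{s,y}}\lesssim\|\Phi_1\|_{\mathcal X}^2 .
\]
Also $(\partial_s-\frac i4\Delta)\cS\Phi=(\cS+2)\mathcal N$.

Compare $\Phi$ with the free solution $\Phi^0$, taking $F=iB$ in the first case and $F=2A$ in the second. The difference of the data and its $r\partial_r$ derivative are $O(\delta^{3/2})$ in $L^2$. The Strichartz estimates with $\mathcal N,\cS\mathcal N\in L^{4/3}_{s,y}$ and a continuity argument, applied first to $\Phi_1$, give
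\[
\|\Phi\|_{\mathcal X}\lesssim\delta^{1/2},\qquad \|\Phi-\Phi^0\|_{\mathcal X}\lesssim\delta^{3/2}.
\]

\step{Step 4: The trace at the origin}
Consider $s\in[1,2]$. Integration along the flow of $\cS$ gives $\|\Phi(s)\|_{L^{12}}+\|\nabla w(s)\|_{L^{12}}\lesssim\delta^{1/2}$. Hence $\|\mathcal N(s)\|_{L^4}\lesssim\delta^{3/2}$. The difference $\Psi=\Phi-\Phi^0$ solves the elliptic equation
\[
\tfrac i4\Delta\Psi+\tfrac1{2s}r\partial_r\Psi=\tfrac1{2s}\cS\Psi-\mathcal N .
\]
The interior $W^{2,4}$ estimate gives $\int_1^2|\nabla\Psi(s,0)|\,ds\lesssim\delta^{3/2}$. By scaling, the same bound holds on each dyadic interval in $[1,S]$, and there are $O(1/\delta)$ of them.

The value $\partial_{\bar y}\Phi(s,0)$ is $e^{-i\varsigma}\beta$ in the first case and $-2ie^{-i\varsigma}\alpha$ in the second. So \eqref{free} gives \eqref{controls} on $[1,S]$. On $[0,1]$, the energy estimates give $\|\nabla w\|_{H^4}+\|\varphi\|_{H^3}\lesssim\sqrt\delta$, and hence $|\alpha|+|\beta|\lesssim\sqrt\delta$. \qed

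\section{The adiabatic limit}

In this section we prove Proposition~\ref{p:adia}.

\subsection{The bootstrap assumptions}
We write
\[
s=\eps^2t,\qquad a=\partial_tv,\qquad \xi=u-v,\qquad \psi=w-w_v,\qquad \varrho=\min(|x|,1/\eps).
\]
Smooth dependence on the data gives $w_v=(\mathring w+\eps\Lambda\varphi+O(\eps^2\Lambda^2))(s,\eps x)$, with the error measured in any Sobolev norm of the variables $(s,y)$. So for $l+j\ge1$, the derivative $\partial_t^l\nabla^jv$ is $O(\eps^{2l+j})$ in $L^\infty$ and $O(\eps^{2l+j-1})$ in $L^2$. Moreover,
\begin{gather}
|\nabla^jw_v|+\eps^{-2}|\nabla^j\partial_tw_v|\lesssim\eps^2(|x|+\Lambda)^{2-j}\qquad(j=0,1),\label{v1}\\
\partial_\zb w_v=\eps^2\big(\beta\zb-2i\Lambda\alpha\big)+O\big(\eps^3(|x|+\Lambda)^2\big).\label{v2}
\end{gather}

Fix a small absolute constant $\eta_0$. Choose $r_0\ge2$ such that $|Q(s)-N|\le\eta_0/2$ in $\R^3$ for $|x|\ge r_0$ and all $s$. For a large constant $K$, we assume on an interval $[0,t_*]\subset[0,S\eps^{-2}]$ that
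\begin{gather}
|V|\le K\eps^2,\qquad |q|\le K\eps^2\jp x,\qquad |\nabla\xi|\le K\jp x^{-2}+\eps,\label{B1}\\
|u-Q(s)|\le\eta_0\ \text{ for }|x|\le r_0,\qquad |\xi|\le\eta_0\ \text{ for }|x|\ge r_0 .\label{B2}
\end{gather}
These hold strictly at $t=0$. The coordinate $w$ is bounded on $|x|\ge r_0$, and we use it only there.

Constants $C$, and those implicit in $\lesssim$, may depend on the background and on the path $Q(s)$, but not on $K$ or $\eps$. Constants $C_K$, and those in $\lesssim_K$, may also depend on $K$. We always take $\eps$ small in terms of $K$. Treating $\jp x^2\ge K/\eps$ and $\jp x^2\le K/\eps$ separately, we get from \eqref{B1}
\begin{equation}\label{qb}
|q|\le C\eps,\qquad |q||\nabla u|\le C\eps^2+C_K\eps^2\jp x^{-1}.
\end{equation}

\subsection{Energy estimates}

\begin{lemma}\label{l:U}
We have $\|V\|\lesssim_K\eps$, and $U=D_\zb V$ satisfies $\|U\|_{L^4}\lesssim_K\eps^{5/2}$.
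\end{lemma}

\begin{proof}
In this proof all constants may depend on $K$. By \eqref{lin} and \eqref{qb}, $\frac d{dt}\|V\|^2\lesssim\eps^2\|V\|^2$. Since $\|V(0)\|\lesssim\eps$, the first bound follows.

Let $Z=D_tV$ and $n=\|Z\|+\eps^3$. By \eqref{cov},
\[
Z=i(D_zU+\kappa q),\qquad D_tU=D_\zb Z-\bar\kappa V .
\]
Since $\|\kappa q\|\lesssim\eps^2\|V\|$, we have $\|D_zU\|\lesssim n$. Then $\|U\|^2\le\|V\|\|D_zU\|\lesssim\eps n$. Applying \eqref{Boch} to $U$ and to $V$ gives
\[
\|DU\|+\big\||\nabla u|\,U\big\|\lesssim n,\qquad \|DV\|^2\lesssim\eps n .
\]

We have $D_tZ=i(D_zD_tU+2\kappa U+\kappa_tq)$. Integration by parts gives
\[
\Re\int iD_zD_tU\,\bar Z=-\Re\int iD_tU\,\overline{(D_tU+\bar\kappa V)}=\Re\int i\bar\kappa V\,\overline{D_tU}.
\]
Hence $\mathcal E=\frac12\|Z\|^2-\Re\int i\bar\kappa V\bar U$ satisfies
\[
\frac{d\mathcal E}{dt}=\Re\int i(2\kappa U+\kappa_tq)\bar Z-\Re\int i(\bar\kappa_tV+\bar\kappa Z)\bar U .
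\]
Using $|\kappa|\lesssim|V||\nabla u|$ and $|\kappa_t|\lesssim|Z||\nabla u|+|V||DV|$, we find
\[
\Big|\frac{d\mathcal E}{dt}\Big|\lesssim\int|V||\nabla u||U||Z|+|q||\nabla u||Z|^2+|q||V||DV||Z|+|V|^2|DV||U|\lesssim\eps^2n^2 .
\]
The correction term in $\mathcal E$ is $O(\eps^3n)$. Also $n(0)\lesssim\eps^3$, because $u(0)$ is holomorphic on $|x|\le1/(2\eps)$ and varies at scale $1/\eps$ elsewhere. Gronwall's inequality gives $n\lesssim\eps^3$. Finally $\|U\|_{L^4}^2\lesssim\|U\|\|DU\|\lesssim\eps^5$.
\end{proof}

Let $P_u$ be the orthogonal projection onto $T_u\Sp^2$. Put
\[
\Xi=V-P_ua,\qquad \mathfrak d^2=\|\xi\|^2+\eps^{-4}\|\Xi\|^2 .
\]
At $t=0$ we have $\mathfrak d\lesssim\sqrt\Lambda$, the main contribution being the tail $c_1/z$.

\begin{lemma}\label{l:d}
We have $\|\partial_t\xi\|\lesssim\eps^2\mathfrak d$, $\|\varrho\nabla\xi\|\lesssim\mathfrak d+1$, and
\begin{equation}\label{dODE}
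\frac d{ds}\mathfrak d^2\le C(\mathfrak d^2+\Lambda)+C\Lambda\eps^{-2}\int|\nabla\xi||\Xi| .
\end{equation}
In particular $\mathfrak d\lesssim\Lambda$.
\end{lemma}

\begin{proof}
The first bound holds because $|a-P_ua|=|a\cdot\xi|$. From $\Delta u=-4u\times V-|\nabla u|^2u$ we get
\[
|\Delta\xi|\le|\nabla\xi|^2+C\big(|\partial_t\xi|+\eps^2|\xi|+\eps|\nabla\xi|\big).
\]
Multiply $\Delta\xi$ by $\tilde\varrho^2\xi$ and integrate by parts, where $\tilde\varrho$ is $\varrho$ cut off to $|x|\ge r_0$. The term $|\nabla\xi|^2$ is absorbed by \eqref{B2}. The region $|x|\le2r_0$ is controlled by the energy. This gives the second bound.

Next we compute $\mathcal L_u(P_ua)$ from $D_j(P_ua)=P_u\partial_ja-(a\cdot u)\partial_ju$. The terms $(a\cdot u)V$ and $i(a\cdot u)D_zq$ cancel. What remains is
\[
\mathcal L_u(P_ua)=P_u\partial_ta-\tfrac14u\times\Delta a+B_1(u)[\nabla a,\nabla u]+B_2(u)[a,\nabla u,q],
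\]
where $B_1$ and $B_2$ are multilinear with smooth coefficients. The same expression with $v$ in place of $u$ vanishes, since $\mathcal L_va=0$. Subtract it, and use \eqref{v1} and \eqref{qb}:
\[
|\mathcal L_u\Xi|\lesssim\eps^4|\xi|+|\nabla\xi|\big(|\nabla a|+\eps|a|\big)\lesssim\eps^4\big(|\xi|+(\varrho+\Lambda)|\nabla\xi|\big).
\]

By \eqref{lin}, $\frac12\frac d{dt}\|\Xi\|^2\le\int|p||q||\Xi|^2+\int|\mathcal L_u\Xi||\Xi|$. For the first integral we use \eqref{qb}. Splitting at $|x|=\sqrt\Lambda$ and using $|\Xi|\lesssim_K\eps^2$ gives
\[
\int\jp x^{-1}|\Xi|^2\le C_K\eps^4\Lambda^{1/2}+\Lambda^{-1/2}\|\Xi\|^2 .
\]
The factors $\Lambda^{\pm1/2}$ absorb the dependence on $K$, and \eqref{dODE} follows. Its last term is $O(\Lambda\mathfrak d)$ by Cauchy--Schwarz, so $\mathfrak d\lesssim\Lambda$.
\end{proof}

\subsection{Pointwise structure of the solution}
Put $r_1=\eps^{-3/4}$ and
\[
\alpha_\eps=\frac1{2\pi i\eps^2}\oint_{|z|=r_0}w_t\,dz,\qquad M_1=\sup_{|x|\le r_0}|\nabla u|,\qquad M_2=\eps^{-2}\sup_{|x|\le r_0}|V| .
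\]

\begin{lemma}\label{l:neck}
For $|x|\ge2\eps^{-2/3}$,
\begin{equation}\label{outer}
|\psi|\lesssim_K\eps^{2/3}\Lambda,\qquad |\nabla\psi|\lesssim_K\eps^{4/3}\Lambda,\qquad |\psi_t|\lesssim_K\eps^{13/6}.
\end{equation}
For $2r_0\le|z|\le r_1/2$,
\begin{gather}
|\nabla w|\le CM_1|z|^{-2}+C_K\eps^{5/4},\qquad |w|\lesssim_K|z|^{-1}+\eps^{1/2},\label{n1}\\
|w_t-\eps^2\alpha_\eps/z|\le CM_2\eps^2|z|^{-2}+C_K\eps^{17/8},\label{n2}\\
|\omega(w)w_\zb-\eps^2\beta\zb|\lesssim_K\eps^2\big(\log|z|+\eps^{1/12}\Lambda|z|\big).\label{n3}
\end{gather}
Moreover $|\alpha_\eps|\le C\Lambda^{-1/2}\mathfrak d+1$.
\end{lemma}

\begin{proof}
On $|x|\ge r_0$ we have $|w_{z\zb}|\lesssim_K\eps^2$ by \eqref{weq}. By Lemma~\ref{l:U}, on the same region
\[
\|\partial_\zb w_t\|_{L^4}\lesssim\|U\|_{L^4}+\eps\|V\|_{L^4}\lesssim_K\eps^{5/2}.
\]
Both bounds also hold for $w_v$. Lemma~\ref{l:d} gives $\|\psi\|+\eps^{-2}\|\psi_t\|\lesssim\Lambda$ there. The Cauchy transform of an $L^4$ function on a disc of radius $\rho$ is bounded by $C\rho^{1/2}$ times its norm. Interior estimates on discs of radius $\eps^{-2/3}$ now give \eqref{outer}.

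For the remaining bounds we work on the annulus $r_0\le|z|\le r_1$. In each case we subtract a Cauchy transform and expand the rest in a Laurent series. Negative powers are estimated on the inner circle, positive powers on the outer circle, and the constant term on either.

For $w_z$, the transform is $O_K(\eps^2r_1)=O_K(\eps^{5/4})$. So are the values on the outer circle, by \eqref{v1} and \eqref{outer}. The residue is small because $\oint w_z\,dz=-\oint w_\zb\,d\zb=O_K(\eps^2)$. Together with $|q|\lesssim_K\eps^2r_1$, this gives the first bound in \eqref{n1}. The second follows by integrating inward from $|z|=r_1/2$.

For $w_t$, the transform is $O_K(r_1^{1/2}\eps^{5/2})=O_K(\eps^{17/8})$, and the outer values are smaller. This gives \eqref{n2}. Taking the $L^2$ norm of \eqref{n2} over $2r_0\le|z|\le\eps^{-1/16}$ gives $\Lambda^{1/2}|\alpha_\eps|\le C\mathfrak d+C_K$.

Finally let $H=\omega(w)w_\zb$. By \eqref{weq},
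\[
\partial_zH=-i\omega(w)w_t+O(|w_\zb|^2)=O_K(\eps^2/|z|+\eps^{17/8}).
\]
Use the conjugate Cauchy transform normalized to vanish at the origin. Its kernel is $\zb/(\pi\bar\zeta(\zb-\bar\zeta))$, so the transform is $O_K(\eps^2\log|z|+\eps^{17/8}\Lambda|z|)$. Subtract it and $\eps^2\beta\zb$ from $H$. The remainder is antiholomorphic. It is $O_K(\eps^2)$ on the inner circle, and $O_K(\eps^{4/3}\Lambda)$ on the outer circle by \eqref{v2} and \eqref{outer}. Its positive powers are therefore $O_K(\eps^{4/3}\Lambda|z|/r_1)$, which gives \eqref{n3}.
\end{proof}

Let $\mathcal K$ be the set of maps in $\M_k$ that are within $2\eta_0$ of some $Q(s)$, uniformly on $\C$. It is compact by Montel's theorem, and it does not depend on $K$.

\begin{lemma}\label{l:core}
Let $\eps\to0$ along a sequence, and choose any times in the bootstrap intervals. Along a subsequence, $s$ converges, $\alpha_\eps\to\alpha_*$, and $u\to Q_*\in\mathcal K$ in $C^1_{loc}$. Moreover, locally uniformly,
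\[
\eps^{-2}V\to X_{Q_*}(\alpha_*,\beta(s)),\qquad \eps^{-2}q\to q_*,\qquad\text{where }|q_*|\le C(1+|\alpha_*|)\jp x .
\]
\end{lemma}

\begin{proof}
Both $\nabla u$ and $\Delta u$ are bounded, and $q\to0$. So $u$ converges to a holomorphic map $Q_*$, which lies in $\mathcal K$ by \eqref{B2} and \eqref{n1}.

The sections $\eps^{-2}V$ and $\eps^{-2}q$ are bounded in $W^{1,4}_{loc}$, by \eqref{B1}, Lemma~\ref{l:U} and $V=iD_zq$. Their limits $h$ and $q_*$ satisfy $D_\zb h=0$ and $iD_zq_*=h$. We express them in the coordinate $w$. By \eqref{n2}, $h=\alpha_*/z+O(|z|^{-2})$, so $h$ is tangent to $\M_k$ at $Q_*$.

The smooth function $H=\omega(Q_*)q_*$ satisfies $i\partial_zH=\omega(Q_*)h$. By \eqref{n3}, $H=\beta\zb+O(\log|z|)$ at infinity. If $\eta$ is a tangent vector with $c_1(\eta)=0$, Stokes' theorem gives
\[
\jp{h,\eta}_{Q_*}=i\int\partial_z(H\bar\eta)=i\pi\beta\,\overline{c_2(\eta)} .
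\]
By \eqref{X}, $h=X_{Q_*}(\alpha_*,\beta)$. In particular $|\partial_zH|\le C(1+|\alpha_*|)\jp z^{-1}$.

By Liouville's theorem, $H$ is the sum of $\beta\zb$, the normalized Cauchy transform of $\partial_zH$, and a constant. The constant is fixed by the vanishing of $H$ at a pole of $Q_*$. This bounds $q_*$ on $|z|\ge r_0$. Let $\mathfrak q$ be the denominator of $Q_*$. Cauchy's formula for the smooth function $H/\bar{\mathfrak q}^2$ then bounds $q_*$ on $|z|\le r_0$. All constants are uniform on $\mathcal K$.
\end{proof}

\subsection{Improvement of \eqref{B1}}
Lemma~\ref{l:core} gives $M_1\le C$ and $M_2\le C(1+|\alpha_\eps|)$ for small $\eps$. We combine it with Lemma~\ref{l:neck}. For $q$, we use Lemma~\ref{l:core} on a disc so large that $C_K\log|z|\le|z|$ outside it. The result is that on $|x|\le r_1/2$,
\begin{equation}\label{sharp}
\begin{gathered}
|\nabla u|\le C\jp x^{-2}+C_K\eps^{5/4},\qquad |q|\le C(1+|\alpha_\eps|)\eps^2\jp x,\\
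|V|\le C(1+|\alpha_\eps|)\eps^2\jp x^{-1}+C_K\eps^{17/8}.
\end{gathered}
\end{equation}

Return to \eqref{dODE}. Use \eqref{sharp} on $|x|\le\Lambda$, and the bound on $\varrho\nabla\xi$ on $|x|\ge\Lambda$. This gives
\[
\eps^{-2}\int|\nabla\xi||\Xi|\lesssim1+|\alpha_\eps|+\Lambda^{-1}\mathfrak d(\mathfrak d+1)\lesssim1+\Lambda^{-1}\mathfrak d^2 .
\]
Hence $\frac d{ds}\mathfrak d^2\lesssim\mathfrak d^2+\Lambda$. We conclude, with constants independent of $K$, that
\begin{equation}\label{dsharp}
\mathfrak d\lesssim\sqrt\Lambda,\qquad |\alpha_\eps|\lesssim1 .
\end{equation}
Now fix $K$ large. Then \eqref{sharp} on $|x|\le r_1/2$, and \eqref{v1} and \eqref{outer} on $|x|\ge r_1/2$, improve each bound in \eqref{B1} by a factor of two.

\subsection{Identification of the limit}
Let $\eps\to0$, and let $[0,t_*]$ be the maximal bootstrap interval. Along a subsequence $\eps^2t_*\to s_*$. By the Arzel\`a--Ascoli theorem, $u(\eps^{-2}s)$, extended as a constant beyond $t_*$, converges in $C([0,s_*];C^1_{loc})$ to a Lipschitz curve $Q_*(s)\in\mathcal K$ with $Q_*(0)=Q(0)$. By Lemma~\ref{l:core},
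\[
\partial_sQ_*=X_{Q_*}(\alpha_*,\beta),
\]
where $\alpha_*=\partial_sc_1(Q_*)$ is the weak limit of $\alpha_\eps$. It remains to show that $\alpha_*=\alpha$.

For $r\ge r_0$, let $\mathfrak c(r)$ and $\mathfrak m(r)$ be the means of $z\psi$ and $\psi_\zb$ over the circle $|z|=r$. By \eqref{weq},
\begin{equation}\label{modes}
\partial_r\mathfrak c=2r\mathfrak m,\qquad \partial_r\mathfrak m=-\frac{2i}r\partial_t\mathfrak c+\frac1\pi\int_0^{2\pi}e^{i\theta}\big(G(w)-G(w_v)\big)\,d\theta .
\end{equation}
We have
\[
|G(w)-G(w_v)|\lesssim\big(|\psi||\nabla w|+|w_v||\nabla\psi|\big)|w_\zb|+|w_v||\nabla w_v||\nabla\psi| .
\]
On $r_0\le|x|\le2/\eps$, the bounds \eqref{v1} and \eqref{B1} therefore give
\[
|x|^{-1}|G(w)-G(w_v)|\lesssim\eps^2(|x|^{-2}+\eps)|\psi|+\eps^3(|x|+\Lambda)|\nabla\psi| .
\]
By Lemma~\ref{l:d} and \eqref{dsharp}, the integral of this over the annulus is $O(\eps^2\sqrt\Lambda)$. For the same reason, the average of $\mathfrak m$ over $r\in[1/\eps,2/\eps]$ is $O(\eps^2\sqrt\Lambda)$. By \eqref{v2}, $\mathfrak m(r_0)=2i\eps^2\Lambda\alpha+O(\eps^2)$.

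Integrate the second equation in \eqref{modes} against $j(r)=\min(1,2-\eps r)$ over $[r_0,2/\eps]$. We obtain
\begin{equation}\label{residue}
\frac d{ds}\,\frac1\Lambda\int_{r_0}^{2/\eps}j\,\mathfrak c\,\frac{dr}r=\alpha(s)+O(\Lambda^{-1/2}).
\end{equation}

Since $\|\psi_t\|\lesssim\eps^2\sqrt\Lambda$, the second equation in \eqref{modes} also gives $|\mathfrak m|\lesssim\eps^2\Lambda$ for $r\le1/\eps$. The first equation then gives $\mathfrak c(r)=\mathfrak c(r_0)+O(1/\Lambda)$ for $r\le1/(\eps\Lambda)$. The remaining range of $r$ contributes $O(\|\psi\|\sqrt{\log\Lambda})=o(\Lambda)$ to the integral in \eqref{residue}.

So the quantity differentiated in \eqref{residue} is $\mathfrak c(r_0)+o(1)$, and it converges to $c_1(Q_*(s))$. Thus $\alpha_*=\alpha$. By uniqueness for the ordinary differential equation, $Q_*(s)=Q(s)$.

This convergence, together with \eqref{n1} and \eqref{outer}, improves \eqref{B2}. By continuity and the continuation criterion, $t_*=S\eps^{-2}$ for all small $\eps$. Every subsequence has the same limit, so Proposition~\ref{p:adia} is proved. \qed

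\end{document}
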